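\documentclass{article}
\usepackage{latexsym,amsmath,amssymb}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}
\newcommand{\B}{\mathcal{B}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title{Time-Periodic Pulsations of a Gaseous Star Governed by the Euler-Poisson Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study radial motions of a self-gravitating polytropic gas with a physical vacuum boundary, for adiabatic exponents $6/5<\gamma\le2$. Makino and Jang constructed solutions which follow a linear pulsation of a Lane-Emden star for a finite time. We construct solutions of the nonlinear equations which are exactly periodic, and hence global, in time. For almost every $\gamma$, every oscillatory radial mode gives rise to such solutions, for a set of amplitudes of density one at zero. For the fundamental mode, the second mode and every mode of odd index, at most countably many $\gamma$ are excluded. The proof is a Nash-Moser iteration in which the acoustic coordinates are among the unknowns.
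\end{abstract}

\section{Introduction}

The subject of this article is the spherically symmetric Euler-Poisson system
\begin{equation}\label{EP}
\rho_t+\frac{(r^2\rho\mathsf u)_r}{r^2}=0,\qquad
\rho(\mathsf u_t+\mathsf u\mathsf u_r)+P_r=-\frac{4\pi g_0\rho}{r^2}\int_0^r\rho\, r'^2dr'
\end{equation}
for a gas with density $\rho$, velocity $\mathsf u$ and pressure $P=A\rho^\gamma$, surrounded by vacuum. We take $6/5<\gamma\le2$, so that the polytropic index $p=1/(\gamma-1)$ lies in $[1,5)$.

For $0\le p<5$ the Lane-Emden function $\Theta$ of index $p$ has a first zero $R$, which is simple \cite{Ch}. It yields equilibria $\bar\rho$ of finite radius. Fix one, and choose the units so that its radius is $1$ and sound takes the time $\pi$ to travel from the center to the surface. The squared sound speed $\theta(r)$ is then a multiple of $\Theta(Rr)$, and
\begin{equation}\label{LE}
\bar\rho\propto\theta^p,\qquad \theta''+\frac2r\theta'=-C_p\theta^p,\qquad \int_0^1\theta^{-1/2}dr=\pi
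\end{equation}
with a constant $C_p>0$.

Let us recall what is known about motions near this equilibrium. Local well-posedness with a physical vacuum is proved in \cite{LXZ,GL}. The equilibrium is nonlinearly unstable for $\gamma<4/3$ \cite{J14}. For $\gamma>4/3$ it is stable in an energy norm as long as the solution exists \cite{Re}. The global classical solutions of \cite{HJ} describe stars which expand forever.

The linearized equation has time-periodic solutions. Makino \cite{M15} proved that on any fixed time interval they approximate true solutions of amplitude $\eps$ up to $O(\eps^2)$, when $\gamma=2,3/2,4/3$ or $5/4$. In \cite{M17} he treated large non-integer $p$. Jang \cite{J16} proved long-time validity of the approximation for all relevant $\gamma$ by weighted energy estimates. These results concern finite time intervals. To our knowledge it has remained open whether a Lane-Emden star can pulsate forever. Temple and Young \cite{TY} have presented a construction of periodic flows for a different problem, the one-dimensional non-isentropic Euler equations without vacuum.

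We use Lagrangian variables as in \cite{M15}. The particle whose equilibrium radius is $r$ is placed at $r(1+y(t,r))$. With
$$q=1+y,\qquad J=q^2(q+ry_r),$$
its density is $\bar\rho/J$, and (\ref{EP}) becomes
\begin{equation}\label{main}
y_{tt}+F(y)=0,\qquad
F(y)=\frac{p\theta'}{r}\big(q^2J^{-\gamma}-q^{-2}\big)-\frac{\theta}{r}q^2J^{-\gamma-1}J_r .
\end{equation}
Let $\lambda_n>0$ be an eigenvalue of $\mathcal L=F'(0)$, with eigenfunction $\Phi_n$.\\

{\bf Main Goal } {\it Find solutions of (\ref{main}), exactly periodic in $t$, such that
$$y=\eps\Phi_n(r)\cos\omega t+O(\eps^2),\qquad \omega=\sqrt{\lambda_n}+O(\eps^2),$$
uniformly for $-\infty<t<\infty$ and $0\le r\le1$.}\\

The equation is quasilinear and singular at both ends, its coefficients are not smooth at the vacuum, and there are small divisors. We solve simultaneously for $y$ and for coordinates in which the sound rays are straight. In these coordinates the linearized operator is a fixed singular wave operator plus a bounded potential.

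Several tools are borrowed. Newton schemes for periodic solutions of wave equations were developed by Craig and Wayne \cite{CW}. Straightening a linearized operator by a change of variables is familiar from the standing wave problem \cite{IPT}. We use the approximate inverses of Zehnder \cite{Z} and the good unknown of Alinhac \cite{A}. The block decomposition and the estimate of products of two small divisors in Lemma \ref{inv} follow the method of Berti and Bolle \cite{BB}.

\section{Analysis of the linearized equation}

Put
$$\xi=\int_0^r\theta^{-1/2}dr,\quad x=\sin^2\frac\xi2,\quad \chi=x(1-x),\quad z=\log\frac{x}{1-x},\quad D=\partial_z=\chi\partial_x .$$
The variable $x$ is that of \cite{M15}, and $\partial_\xi=\sqrt\chi\,\partial_x$. For functions of $(\tau,x)\in\mathbb T\times(0,1)$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$, let
$$\|f\|_{i,s}=\sum_{k\le i}\|\partial_x^kf\|_{C^s(\mathbb T\times\mathbb R_z)},\qquad
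\B_i=\{f:\|f\|_{i,s}<\infty\ \mbox{for all } s\}.$$
We need only $i=0,1,2$. The space $\B_2$ contains $(1-x)^{p+1}$ for all $p\geq1$, integer or not.

Each $\B_i$ is an algebra, preserved by $\partial_\tau$ and $D$, and $\chi\B_i\subset\B_{i+1}$. The usual product, composition and interpolation inequalities in the index $s$ follow from those for $C^s$. We may identify $f$ with $\partial_x^if$ and the traces $\partial_x^kf|_{x=1/2}$, $k<i$. Convolving these in $(\tau,z)$ gives smoothing operators $S_N$ which preserve parity in $\tau$ and satisfy
$$\|S_Nf\|_{i,s+k}\le CN^k\|f\|_{i,s},\qquad \|f-S_Nf\|_{i,s}\le CN^{-k}\|f\|_{i,s+k}.$$

Let $\varrho=x^{3/2}(1-x)^p$, and set
$$\Lambda=\varrho^{-1}\partial_x\varrho\chi\partial_x,\qquad \mathcal Ig=\frac1{\varrho\chi}\int_0^x\varrho g\,dx .$$
The Jacobi operator $-\Lambda$ is self-adjoint in $L^2(\varrho\,dx)$ under the condition that the flux $\varrho\chi f_x$ vanish at both ends. Its eigenvalues are $(j-1)(j+p+3/2)$, $j\ge1$. On functions with $\int_0^1\varrho g\,dx=0$ we have
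\begin{equation}\label{hardy}
\|\mathcal Ig\|_{i,s}\le C_s\|g\|_{i,s}.
\end{equation}
Indeed $\mathcal Ig=(1-x)^{-p-1}\int_0^1t^{3/2}(1-tx)^pg(tx)dt$ near $x=0$, and there is a similar formula near $x=1$. The same holds for the weight $\chi^{-1/2}$ in place of $\varrho$.

It will be useful to follow $\theta$ and $\mathcal L$ down to $p=0$.

\begin{Lemma}\label{equil}
1) Let $r^2$ play the role of $x$ in the definition of $\B_0$. Then $\theta/(1-r^2)\in\B_0$ is positive on $[0,1]$, and is holomorphic in $p$ near $[0,5)$.

2) For $1\le p<5$ the functions $r^2/x$, $\theta/(1-x)$ and $\theta'/r$ belong to $\B_2$, and the first two are positive on $[0,1]$. They depend smoothly on $p\in(1,5)$.
\end{Lemma}

The proof is in Appendix 1. For $p\geq1$ there are therefore $\beta_1,\beta_2\in\B_2$ such that $ry_r=\beta_1xy_x$ and
$$\frac\theta rJ_r=q^2(Dy_x+\beta_2y_x)+2q\chi y_x^2 .$$
Thus $F(y)$ is a smooth function of $y,y_x,Dy_x$ and of coefficients in $\B_2$. It maps small elements of $\B_2$ into $\B_1$. Differentiation of (\ref{main}) gives
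\begin{equation}\label{Fprime}
F'(y)h=-\frac{(\varrho\chi b_0^2\,a\,h_x)_x}{\varrho b_0^2}+Wh,\qquad a=q^4J^{-\gamma-1},\quad W=F'(y)1 .
\end{equation}
Here $b_0^2=(r^2/x)^2(\theta/(1-x))^{p+1/2}$, so that $\varrho b_0^2dx=r^4\theta^pdr$. In particular
\begin{align}
\mathcal Ly&=-\frac{(r^4\theta^{p+1}y')'}{r^4\theta^p}+(p-3)\frac{\theta'}ry\nonumber\\
&=-\frac1r\big(\theta(ry'+3y)\big)'+p\theta'\Big(\frac yr-y'\Big).\label{L}
\end{align}
We realize $\mathcal L$ in $L^2(r^4\theta^pdr)$ with vanishing flux at both ends. In the physical range its spectrum was studied in \cite{Be,Li}.

\begin{Proposition}\label{spec}
The spectrum consists of simple eigenvalues $\lambda_1<\lambda_2<\cdots$, which are analytic in $p\in[0,5)$. We have $\lambda_n>0$ for $n\ge2$, while $\lambda_1>0$ if and only if $p<3$.

Normalize the eigenfunctions by $\Phi_n(1)=1$. In the variable $r^2$, the function $\Phi_n\in\B_1$ is holomorphic in $p$, and $(\mathcal L-\lambda)^{-1}:\B_0\to\B_1$ is meromorphic in $(p,\lambda)$. In the variable $x$ we have $\Phi_n\in\B_2$ for $p\geq1$, smoothly in $p>1$.
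\end{Proposition}

{\bf Proof}\ The solutions of $(\mathcal L-\lambda)y=f$ which are regular at the endpoint $r_*=0$ or $1$ satisfy the Volterra equation
$$y'=\frac1{r^4\theta^{p+1}}\int_{r_*}^r r^4\theta^p\Big(\big((p-3)\theta'/r-\lambda\big)y-f\Big)dr .$$
By Lemma \ref{equil} and the averaging formula used for (\ref{hardy}), they have the stated regularity near $r_*$ and are holomorphic in $(p,\lambda)$. Matching them gives the resolvent. Its poles are the zeros of the Wronskian of the two regular homogeneous solutions, and these zeros are simple in $\lambda$ by Green's identity. They therefore move analytically with $p$. Their order is preserved, because $\Phi_n$ is characterized by having $n-1$ zeros.

For $p=0$ we have $\theta=(1-r^2)/4$. This is the homogeneous star (cf.\ \cite{St}). In terms of the Legendre polynomials,
\begin{equation}\label{p0}
\lambda_n=n(n+\tfrac12),\qquad r\Phi_n'+3\Phi_n=P_{2n}'(r)/r,\qquad \int_0^1r^4\Phi_n^2dr=\frac1{4n+1}.
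\end{equation}
To verify this, apply $r\partial_r+3$ to (\ref{L}). The resulting $\Phi_n$ are polynomials in $r^2$ of degree $n-1$, so they are complete.

For $p>0$, a computation with (\ref{LE}) shows that
$$y_*=(p-3)\frac{\theta'}{C_pr\theta^p}+p-1$$
solves $\mathcal Ly_*=0$ and is regular at $r=0$. It is unbounded at $r=1$ unless $p=3$. Hence $0$ is an eigenvalue only for $p=3$, and then it is $\lambda_1$, since $y_*$ is constant. Finally $\mathcal L1<0$ for $p>3$. The signs follow by continuity. $\blacksquare$\\

The next proposition shows that no resonance persists as $p$ varies.

\begin{Proposition}\label{nondeg}
No $\lambda_n$ is constant in $p$. If $\ell\ge0$ is an integer and $(\ell,j)\ne(1,n)$, then $\lambda_j-\ell^2\lambda_n$ does not vanish identically.
\end{Proposition}

{\bf Proof}\ The cases $\ell=0,1$ are clear. So is the case $n=1$, because $\lambda_1(3)=0<\lambda_j(3)$ for $j\geq2$. Let $n\ge2$ and $\ell\geq 2$. We compute $\lambda_n'(0)$.

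Write $\partial_p\theta|_{p=0}=g\cdot(1-r^2)/4$. By (\ref{LE}), the three-dimensional Laplacian of this function is a constant plus $-\frac32\log(1-r^2)$. The function therefore equals $\sum_{k\ge1}c_k(r^{2k}-1)$, with $c_k=3/(4k(k-1)(2k+1))>0$ for $k\ge2$. It follows that
$$g=g_0-\sum_{i\ge1}g_ir^{2i},\qquad g_i>0\ \ (i\geq1),\qquad \sum g_i<\infty .$$
The last condition in (\ref{LE}) gives $\int_0^1g\,(1-r^2)^{-1/2}dr=0$. Differentiate the second form of (\ref{L}) in $p$, pair with $r^4\Phi_n$, and use (\ref{p0}). This gives
$$\frac{\lambda_n'(0)}{\lambda_n(0)}=A_n+B_n,\qquad A_n=\int_{-1}^1g\psi_{2n}^2dr,\qquad B_n=\frac{2n-3}{n(2n+1)},$$
where $\psi_l$ is $\sqrt{1-r^2}P_l'$, normalized in $L^2(-1,1)$.

Now $r\psi_l=\alpha_{l+1}\psi_{l+1}+\alpha_l\psi_{l-1}$, where $\alpha_l=\sqrt{(l^2-1)/(4l^2-1)}$ increases to $1/2$. The moment $\int r^{2i}\psi_l^2dr$ is a sum of products of the $\alpha$'s over closed paths starting at $l$. It therefore increases with $l$ to
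$$4^{-i}\binom{2i}i=\frac2\pi\int_0^1\frac{r^{2i}\,dr}{\sqrt{1-r^2}}.$$
Hence $A_n$ decreases to $0$. In particular $\lambda_n'(0)>0$.

If $\lambda_j\equiv\ell^2\lambda_n$, then $j>n$ and $A_j+B_j=A_n+B_n$, so $B_j\ge B_n$. But $B_3>B_4>\cdots$ and $B_8<B_2$. Thus $n=2$ and $3\le j\le7$. For these $j$ the ratio $\lambda_j(0)/\lambda_2(0)=j(2j+1)/10$ is not an integer. $\blacksquare$

\section{Statement of the main result}

Put $\Gamma_1=(4/3,2]$, and $\Gamma_n=(6/5,2]$ for $n\ge2$. These are the exponents for which $\lambda_n>0$. We consider the following property of $\gamma\in\Gamma_n$.\\

{\bf (P$_n$) } {\it There is a measurable set $\mathcal E\subset(0,1)$ with
$$\lim_{\eta\to0}\eta^{-1}|\mathcal E\cap(0,\eta)|=1$$
such that, for every $\eps\in\mathcal E$, equation (\ref{main}) has a solution $y\in C^2(\mathbb R\times[0,1])$ which is even in $t$ and has least period $2\pi/\omega$. It satisfies $|\omega-\sqrt{\lambda_n}|\le C\eps^2$ and
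\begin{equation}\label{est}
\sup_{\mathbb R\times[0,1]}\big|\partial_t^k\partial_r^i\big(y-\eps\Phi_n\cos\omega t\big)\big|\le C_k\eps^2\qquad(k\ge0,\ i\le2).
\end{equation}
The solution is smooth in $(t,r^2)$ for $r<1$, and up to $r=1$ if $p$ is an integer.}

\begin{Theorem}\label{T1}
1) For almost every $\gamma\in(6/5,2]$, property (P$_n$) holds for all $n$ with $\lambda_n>0$.

2) If $n=2$ or $n$ is odd, then (P$_n$) holds for all but countably many $\gamma\in\Gamma_n$.
\end{Theorem}

So, apart from countably many exponents, every star with $6/5<\gamma\le2$ has infinitely many families of periodic pulsations. This includes the unstable stars. The free boundary is
$$R_F(t)=1+\eps\cos\omega t+O(\eps^2)\qquad\mbox{for all }t.$$
Since $\rho=\bar\rho/J$, the quantity $\rho^{\gamma-1}$ vanishes there exactly to first order. Thus the vacuum is physical for all time. For $|t|\le1/\eps$ we may replace $\omega$ by $\sqrt{\lambda_n}$ in (\ref{est}), which gives the estimate of \cite{M15} on that interval.

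Part 2) comes from a criterion for an individual $\gamma$. Its first hypothesis is
\begin{equation}\label{NR}
\ell\sqrt{\lambda_n}\notin\mathbb Z\quad(\ell\ge1),\qquad \ell^2\lambda_n\ne\lambda_j\quad(\ell\geq0,\ (\ell,j)\ne(1,n)).
\end{equation}
By Proposition \ref{nondeg}, this fails for at most countably many $\gamma$. Under (\ref{NR}), equation (\ref{main}) has a formal solution, even and $2\pi$-periodic in $\tau=\omega t$, of the form
$$y=\eps\Phi_n\cos\tau+\eps^2(y_{20}+y_{22}\cos2\tau)+\cdots,\qquad\omega^2=\lambda_n+\eps^2\lambda^{(2)}+\cdots.$$
The coefficients shown are uniquely determined. By (\ref{Fprime}), sound rays obey $d\tau/d\xi=\pm\omega a^{-1/2}$. Write
$$\omega a^{-1/2}=\sqrt{\lambda_n}\big(1+\eps a_1(\xi)\cos\tau+\eps^2a_2(\tau,\xi)+\cdots\big),$$
and extend $a_1,a_2$ evenly to $\xi\in\mathbb T$. Let $\av$ denote the mean value, and let $a_1=\sum\hat a_1(k)e^{\mathrm ik\xi}$. We define the {\it twist}
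\begin{equation}\label{twist}
\mathcal T_n=2\av(a_2)-\lambda_n\sum_{k\in\mathbb Z}\frac{\hat a_1(k)^2}{\lambda_n-k^2}.
\end{equation}
It measures how the rotation number of the rays changes with the amplitude.

\begin{Theorem}\label{T2}
If $\gamma\in\Gamma_n$ satisfies (\ref{NR}) and $\mathcal T_n\ne0$, then (P$_n$) holds.
\end{Theorem}

No Diophantine condition on $\gamma$ is required here.

\section{Proof of the main result}

In this section we prove Theorem \ref{T1}, 1) and Theorem \ref{T2} together. Fix $n$, and fix $p_0$ at which $\lambda_n>0$ and (\ref{NR}) holds. We distinguish two cases.
\begin{itemize}
\item[(a)] $p_0>1$ and $\lambda_n'(p_0)\ne0$. Then $I$ is a small compact interval around $p_0$ on which $\lambda_n'\neq0$.
\item[(b)] $\mathcal T_n(p_0)\ne0$. Then $I=\{p_0\}$.
\end{itemize}
By shrinking $I$ we can make (\ref{NR}) hold uniformly on $I$ for any prescribed finite range of $\ell$. Put
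$$\eps=\eta\alpha,\qquad \delta=\eta^2,\qquad \tfrac12\le\alpha\le1,$$
where $\eta$ is a small power of $1/2$.

All objects will depend on $(p,\alpha)$ in a closed subset of $I\times[\frac12,1]$. The symbol $\|\cdot\|_s$ denotes the supremum of the appropriate norm $\|\cdot\|_{i,s}$ over this set, plus the corresponding Lipschitz constant in $(p,\alpha)$. Constants do not depend on the set or on $\eta$. The integers $\sigma$ and $\kappa$ below are enlarged finitely many times. They do not depend on $s$ or on the integers $M,L$ introduced later.\\

\textbullet\ {\bf The extended equation.} The unknown is
$$u=(Y,T,X,\lambda,\nu)\in\B_2\times\B_2\times\B_1\times\mathbb R^2,$$
with $Y,X$ even and $T$ odd in $\tau$. It lies near
$$u_0=(\Phi_n\cos\tau,0,0,\lambda_n,\sqrt{\lambda_n}).$$
It determines a diffeomorphism $\Psi(\tau,z)=(\tau+T,z+X)$ of $\mathbb T\times\mathbb R$, and the functions $w=Y\circ\Psi^{-1}$ and $y=\eps w$. Write $\Psi^*$ for the pull-back and $\mathcal J$ for the Jacobian determinant of $\Psi$. Then
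\begin{align}
\Psi^*\partial_\tau&=\mathcal J^{-1}\big((1+DX)\partial_\tau-X_\tau D\big),\nonumber\\
\Psi^*\partial_x&=\mathcal J^{-1}\vartheta\big(-T_x\partial_\tau+(1+T_\tau)\partial_x\big),\label{pull}
\end{align}
where $\vartheta=\chi/\Psi^*\chi=e^{-X}(1-x+xe^X)^2$. All coefficients are in $\B_1$, and it follows that $\Psi$ and $\Psi^{-1}$ preserve $\B_0,\B_1,\B_2$.

The principal part of $\lambda\partial_\tau^2+F'(y)$ is the symmetric tensor $\mathsf g=\lambda\partial_\tau^2-\chi^{-1}aD^2$. Define $\Omega,E_1,E_2$ by
\begin{equation}\label{metric}
\Psi^*\mathsf g=\Omega\big((\nu^2+E_1)\partial_\tau^2+2E_2\partial_\tau D-\chi^{-1}D^2\big).
\end{equation}
By (\ref{pull}) they belong to $\B_1$, and $\Omega$ is close to $1$. Put
$$E_0=\Psi^*\big(\lambda w_{\tau\tau}+\eps^{-1}F(\eps w)\big),\qquad \PP(u)=(E_0,E_1,E_2)\in\B_1^3 .$$
The components $E_0,E_1$ are even in $\tau$, and $E_2$ is odd. A zero of $\PP$ gives a solution $\eps w(\sqrt\lambda\,t,x)$ of (\ref{main}). For $\eps=0$ we have $\PP(u_0)=0$.

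By (\ref{pull}), $\PP$ is built from derivatives of $u$, products, and smooth functions. No composition with $\Psi^{-1}$ occurs, and an equilibrium coefficient $f(z)$ enters only as $f(z+X)$. The Moser inequalities therefore give, for small $\|u-u_0\|_\sigma$ and $\|h\|_\sigma$,
\begin{gather}
\|\PP(u)\|_s\le C_s(1+\|u\|_{s+\sigma}),\qquad \|\PP'(u)h\|_0\le C\|h\|_\sigma,\nonumber\\
\|\PP(u+h)-\PP(u)-\PP'(u)h\|_0\le C\|h\|_\sigma^2 .\label{moser}
\end{gather}
The same applies to all coefficients constructed from $u$ below. They are also smooth in $\eps$, including at $\eps=0$.

We call a linear operator $\mathcal A$ depending on $u$ {\it tame} if
$$\|\mathcal Af\|_s\le C_s(\|f\|_{s+\sigma}+\|u\|_{s+\sigma}\|f\|_\sigma)\qquad\mbox{for all }s,$$
and {\it $\delta$-tame} if $\delta^\kappa\mathcal A$ is tame. Both classes are closed under composition.

For the uniquely solvable linear problems below it suffices to prove the bound for fixed $(p,\alpha)$. Indeed, the difference of the solutions at two parameter values solves the problem at one of them, with a source given by the differences of the data and of the coefficients. A second application of the bound gives the Lipschitz estimate, with larger $\sigma$ and $\kappa$.\\

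\textbullet\ {\bf The derivative.} Define $b\in\B_1$ and $V\in\B_0$ by
$$\varrho\chi b^2=\Omega\mathcal J\,\Psi^*(\varrho\chi b_0^2),\qquad V=\Omega^{-1}\Psi^*W-b^{-1}(\nu^2b_{\tau\tau}-\Lambda b),$$
with $b>0$, and put
\begin{align}
\mathcal PH&=\Omega b^{-2}\big(\nu^2(b^2H_\tau)_\tau-\varrho^{-1}(\varrho\chi b^2H_x)_x\big)+H\Psi^*W\label{P}\\
&=\Omega b^{-1}(\nu^2\partial_\tau^2-\Lambda+V)(bH).\nonumber
\end{align}
For $\eps=0$ and $u=u_0$ we have $b=b_0$ and $-\Lambda+V=b_0\mathcal Lb_0^{-1}$.

For a vector field $v=v^0\partial_\tau+v^1D$ with $v^0\in\B_2$ odd and $v^1\in\B_1$ even, and a number $\dot\nu$, put
$$\mathcal C(v,\dot\nu)=\Big(\nu^2\big(2Dv^1+(1-2x)v^1-2v^0_\tau\big)-2\nu\dot\nu,\ \ v^0_x-\nu^2v^1_\tau\Big).$$
Let $\mathcal S$ be the derivative of $(E_1,E_2)$ with respect to $(Y,\lambda)$. It is tame.

\begin{Lemma}\label{deriv}
Let $H\in\B_2$ be even, and put
\begin{equation}\label{udot}
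\dot u=(H+vY,\ v^0+vT,\ v^1+vX,\ \dot\lambda,\ \dot\nu).
\end{equation}
Then
$$\PP'(u)\dot u=\big(\mathcal PH+\dot\lambda\Psi^*w_{\tau\tau},\ \ \mathcal C(v,\dot\nu)+\mathcal S(H,\dot\lambda)\big)+\mathcal Q,$$
where $\|\mathcal Q\|_0\le C\|\PP(u)\|_\sigma\|(H,v)\|_\sigma$.
\end{Lemma}

{\bf Proof}\ Since $\chi\B_1\subset\B_2$, the increment (\ref{udot}) lies in the space of unknowns. We treat its parts separately.

First vary $(Y,\lambda,\nu)$ with $\Psi$ fixed. By (\ref{Fprime}), $\lambda\partial_\tau^2+F'(y)-W$ is the divergence form operator of $\mathsf g$ with respect to the density $\varrho\chi b_0^2\,d\tau dz$. By (\ref{metric}), the pull-back of $\lambda\partial_\tau^2+F'(y)$, applied to $H$, therefore equals $\mathcal PH$ plus
$$\Omega b^{-2}\Big((b^2E_1H_\tau+b^2E_2DH)_\tau+(\varrho\chi)^{-1}D(\varrho\chi b^2E_2H_\tau)\Big).$$
This term lies in $\B_1$, and we include it in $\mathcal Q$.

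The part containing $v$ arises from composing $\Psi$ and $Y$ on the right with the flow of $v$. This leaves $w$ unchanged. So $E_0$ varies by $vE_0$, and $\Psi^*\mathsf g$ varies by its Lie derivative. The Lie derivative of $\nu^2\partial_\tau^2-\chi^{-1}D^2$ has the components
$$-2\nu^2v^0_\tau,\qquad v^0_x-\nu^2v^1_\tau,\qquad \chi^{-1}\big(2Dv^1+(1-2x)v^1\big).$$
Those of $E_1\partial_\tau^2+2E_2\partial_\tau D$ are bilinear in $(E_1,E_2)$ and $v$, and lie in $\B_1$. Since $\nu^2+E_1$ and $E_2$ are ratios of components, $\Omega$ drops out. Differentiating these ratios gives $\mathcal C$ and further terms of $\mathcal Q$. $\blacksquare$\\

The first small divisor condition is
\begin{equation}\label{D1}
\dist(\nu\ell,\mathbb Z)\ge\delta\ell^{-2}\qquad(\ell\ge1).
\end{equation}

\begin{Lemma}\label{CR}
Under (\ref{D1}), the equation $\mathcal C(v,\dot\nu)=(g_1,g_2)$, with $g_1\in\B_1$ even and $g_2\in\B_1$ odd, has a unique solution. The solution operator is $\delta$-tame.
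\end{Lemma}

{\bf Proof}\ Put $\zeta=\sqrt\chi\,v^1$. The equations read
$$\zeta_\xi-v^0_\tau=\frac{g_1}{2\nu^2}+\frac{\dot\nu}\nu,\qquad v^0_\xi-\nu^2\zeta_\tau=\tfrac12g_2\sin\xi,\qquad \zeta|_{\xi=0,\pi}=0 .$$
Extend $v^0,g_1,g_2$ evenly and $\zeta$ oddly to $\xi\in\mathbb T$. For $Z=v^0+\nu\zeta$ the problem is equivalent to
$$Z_\xi-\nu Z_\tau=\frac{g_1}{2\nu}+\tfrac12g_2\sin\xi+\dot\nu\qquad\mbox{on }\mathbb T^2.$$
We choose $\dot\nu$ so that the right side has mean zero. Parity forces $\av Z=0$. Each harmonic $\ell\ne0$ in $\tau$ solves a periodic ordinary differential equation, whose solution operator has norm $O(\delta^{-1}\ell^2)$ in $L^\infty$. This bounds all $\partial_\tau^kv^0$.

Next we have
$$v^1=\mathcal I\Big(v^0_\tau+\frac{g_1}{2\nu^2}+\frac{\dot\nu}\nu\Big),\qquad v^0_x=\nu^2v^1_\tau+g_2,$$
where $\mathcal I$ is taken with the weight $\chi^{-1/2}$. The first identity bounds all $\partial_\tau^kv^1$. The two equations express $Dv^0$ and $Dv^1$ through $v$, $v_\tau$ and the data, so each $D$ can be traded for one $\partial_\tau$. Hence $v^0,v^1\in\B_0$. The two identities and (\ref{hardy}) then give successively $v^0\in\B_1$, $v^1\in\B_1$ and $v^0\in\B_2$. The total loss of derivatives does not depend on $s$. $\blacksquare$\\

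Let $[U]_s$ denote the norm of $H^s(\mathbb T;L^2(\varrho\,dx))$.

\begin{Lemma}\label{reg}
Let $U$ be smooth in $\tau$ with values in the domain of $\Lambda$, and let $(\nu^2\partial_\tau^2-\Lambda+V)U=f\in\B_0$. Then $U\in\B_1$, with a tame bound in terms of the norms $[U]_s+\|f\|_{0,s}$. If $H=U/b$ satisfies $\mathcal PH\in\B_1$, then $H\in\B_2$, with a tame bound in terms of $[U]_s+\|\mathcal PH\|_{1,s}$.
\end{Lemma}

{\bf Proof}\ Put $g=\nu^2U_{\tau\tau}+VU-f$, so that $U_x=\mathcal Ig$. Consider the weights
$$m_i=1+\chi^{i/2}(\varrho\chi)^{-1/2}.$$
By the Schwarz inequality, $U_x$ and $U$ are $O(m_0)$, and so are their $\tau$-derivatives. If $g=O(m_i)$, then $U_x=O(m_i)$ and $U=O(m_{i+1})$. The weight $m_6$ is bounded because $p<5$. Each step loses two $\tau$-derivatives and uses the product inequality once. After finitely many steps we obtain tame bounds for $\sup|\partial_\tau^kU|$ and $\sup|\partial_\tau^kU_x|$.

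Since $D^2U=\chi g-(\frac32(1-x)-px)DU$, we have for $s\geq2$
$$\|U\|_{0,s}\le C_s\big(\sup|\partial_\tau^sU|+\sup|\partial_\tau^{s-1}DU|+\|U\|_{0,s-1}+\|VU-f\|_{0,s-2}\big).$$
Induction on $s$ gives the tame bound in $\B_0$, and (\ref{hardy}) gives it in $\B_1$. Finally, (\ref{P}) shows that
$$b^2H_x=\mathcal I\Big(\nu^2(b^2H_\tau)_\tau+b^2\Omega^{-1}(H\Psi^*W-\mathcal PH)\Big),$$
and the right side belongs to $\B_1$. $\blacksquare$\\

\textbullet\ {\bf An approximate solution.} Let $\mathfrak A$ be the algebra of series $\sum\eps^if_i$ in which $f_i$ contains only harmonics $e^{\mathrm i\ell\tau}$ with $|\ell|\le i$ and $\ell\equiv i\pmod2$.

\begin{Lemma}\label{formal}
Let $M\ge4$, and let (\ref{NR}) hold on $I$ for $\ell\le M+1$. There is $u^*=u_0+\eps u_1+\dots+\eps^Mu_M$, with coefficients Lipschitz in $p$, such that $\|\PP(u^*)\|_s\le C_s\eta^{M+1}$. Its components satisfy $\eps Y,T,X,\lambda,\nu\in\mathfrak A$, and
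\begin{equation}\label{nu}
\lambda=\lambda_n+O(\eps^2),\qquad \nu=\sqrt{\lambda_n}\big(1+\tfrac12\mathcal T_n\eps^2\big)+O(\eps^4).
\end{equation}
\end{Lemma}

{\bf Proof}\ Suppose that $u_1,\dots,u_{i-1}$ have been found, and let $\eps^if$ be the leading term of the residual. The Taylor series of $\eps E_0,E_1,E_2$ belong to $\mathfrak A$. We solve $\PP'(u_0)u_i=-f$ at $\eps=0$ by Lemma \ref{deriv}. There
$$\mathcal Q=0,\qquad \mathcal P=\lambda_n\partial_\tau^2+\mathcal L,\qquad \mathcal S(H,\dot\lambda)=(\dot\lambda,0).$$
Choose $\dot\lambda$ so that the first harmonic is solvable, and take $H$ orthogonal to $\Phi_n\cos\tau$. Then find $(v,\dot\nu)$ as in Lemma \ref{CR}. Only harmonics $|\ell|\le i+1$ occur, so all divisors are bounded below on $I$. Lemma \ref{reg} gives $H\in\B_2$. These steps do not mix harmonics, and $\dot\lambda=\dot\nu=0$ for odd $i$. Hence (\ref{udot}) has the required form.

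It remains to compute $\nu$. To second order, $\eps w$ is the formal solution of Section 3. Write $\Psi^{-1}=(\tau',\xi')$ in the variables $(\tau,\xi)$. Extend $\tau'$ evenly and $\xi'-\xi$ oddly to $\xi\in\mathbb T$, and put
$$\Xi=\tau'-\nu(\xi'-\xi)=\tau+\eps\Xi_1+\eps^2\Xi_2+\cdots,$$
where the $\Xi_i$ are functions on $\mathbb T^2$. By (\ref{metric}), with $\omega=\sqrt\lambda$,
$$(\partial_\xi+\omega a^{-1/2}\partial_\tau)\Xi=\nu+O(\eps^3).$$
Put $\nu_0=\sqrt{\lambda_n}$. The terms of first order give
$$\Xi_1=-\nu_0\sum_k\frac{\hat a_1(k)}{\nu_0-k}\sin(\tau-k\xi).$$
Averaging the terms of second order shows that the coefficient of $\eps^2$ in $\nu$ is
$$\nu_0\av(a_2)-\frac{\nu_0^2}2\sum_k\frac{\hat a_1(k)^2}{\nu_0-k}=\frac{\nu_0}2\mathcal T_n .\qquad\blacksquare$$

\textbullet\ {\bf The small divisors.} From now on $\|u-u^*\|_\sigma\le\eta^4$. Let $\bar V(x)$ be the mean of $V$ in $\tau$, and let $\mu_1<\mu_2<\cdots$ be the eigenvalues of $-\Lambda+\bar V$. By the min-max principle,
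\begin{equation}\label{mu}
|\mu_j-(j+\beta)^2|\le C,\qquad\beta=(2p+1)/4 .
\end{equation}
The second small divisor condition is
\begin{equation}\label{D2}
|\nu^2\ell^2-\mu_j|\ge\delta\ell^{-1/2}\qquad(\ell\ge2,\ j\ge1).
\end{equation}

\begin{Lemma}\label{inv}
Let $I$ and $\eta$ be small enough, and assume (\ref{D1}) and (\ref{D2}). There is a $\delta$-tame operator which assigns to each even $f\in\B_1$ an even $H\in\B_2$ and a number $\dot\lambda$ with $\mathcal PH+\dot\lambda\Psi^*w_{\tau\tau}=f$.
\end{Lemma}

{\bf Proof}\ Put $e=b_0\Phi_n\cos\tau$ and $\tilde e=-b\Omega^{-1}\Psi^*w_{\tau\tau}$. Let $\varpi(U)=(U|e)/(e|e)$, with the inner product of $L^2(\varrho\,d\tau dx)$. We invert
$$\mathcal HU=(\nu^2\partial_\tau^2-\Lambda+V)U-\varpi(U)\tilde e$$
on even functions. If $\mathcal HU=b\Omega^{-1}f$, then $H=U/b$ and $\dot\lambda=\varpi(U)$ solve the problem. By Lemma \ref{reg}, it suffices to prove unique solvability with a $\delta$-tame bound in the norms $[\,\cdot\,]_s$.

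Expand in $e^{\mathrm i\ell\tau}$, $\ell\in\mathbb Z$. Let $\Pi$ be the orthogonal projection of $L^2(\varrho\,dx)$ onto $b_0\Phi_n$. On even functions $\mathcal H=\mathcal D+\mathcal R$, where $\mathcal D$ is block diagonal and
$$\mathcal D_\ell=-\nu^2\ell^2-\Lambda+\bar V-1_{|\ell|=1}\Pi,\qquad \mathcal R=V-\bar V-\varpi(\cdot)(\tilde e-e).$$
Both operators commute with $\tau\mapsto-\tau$, so we may invert their sum on all functions.

The blocks $\mathcal D_\ell$ are self-adjoint. Let $d_\ell$ be the distance from $0$ to the spectrum of $\mathcal D_\ell$. Given $L\geq5$, shrink $I$ so that (\ref{NR}) holds on it for $\ell\le L+5$. For small $\eta$ we then have
\begin{equation}\label{dl}
d_\ell\ge c_L>0\quad(|\ell|\le L+5),\qquad d_\ell\ge\delta\langle\ell\rangle^{-1/2}\quad(\ell\in\mathbb Z),
\end{equation}
where $\langle\ell\rangle=\max(1,|\ell|)$. Constants without the index $L$ are independent of $L$.

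Write $h=|\ell-\ell'|$. At $u=u^*$ the series of $V$ and $\eps\tilde e$ belong to $\mathfrak A$. Hence
\begin{equation}\label{R}
\|\mathcal R_{\ell\ell'}\|\le C\eta,\qquad \|\mathcal R_{\ell\ell'}\|\le C\eta^4h^{-3}\quad(h\ge6),
\end{equation}
and $\mathcal R_{\ell\ell}=0$ unless $|\ell|=1$. We also have $\|\mathcal R_{\ell\ell'}\|\le C_s\langle h\rangle^{-s}\|u\|_{s+\sigma}$.

Let $2\le\ell<\ell'\le2\ell$. By (\ref{mu}), $\nu\ell-\beta$ lies within $(d_\ell+C)/(\nu\ell)$ of an integer, and similarly for $\ell'$. Subtracting gives
\begin{equation}\label{sep}
d_\ell+d_{\ell'}\ge c\,\ell\,\dist(\nu h,\mathbb Z)-C .
\end{equation}
We claim that
\begin{equation}\label{prod}
d_\ell d_{\ell'}\ge c\,\delta^3h^{-2}\qquad\mbox{for all }\ell\ne\ell'.
\end{equation}
Let $C'$ be a large constant. If $\max(|\ell|,|\ell'|)\le C'\delta^{-1}h^2$, the claim follows from (\ref{dl}). Otherwise $\ell$ and $\ell'$ have the same sign and differ by a factor less than $2$. Then (\ref{sep}) and (\ref{D1}) show that the larger of $d_\ell,d_{\ell'}$ is at least $c|\ell|\delta h^{-2}$. Together with (\ref{dl}) this proves (\ref{prod}).

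Now consider $\mathcal K=|\mathcal D|^{-1/2}\mathcal R|\mathcal D|^{-1/2}$. There are three cases.
\begin{itemize}
\item If $h\ge6$, then (\ref{R}), (\ref{prod}) and $\delta=\eta^2$ give $\|\mathcal K_{\ell\ell'}\|\le C\eta h^{-2}$.
\item If $h\le5$ and $\min(|\ell|,|\ell'|)\le L$, then $\|\mathcal K_{\ell\ell'}\|\le C_L\eta$.
\item If $1\le h\le5$ and $\min(|\ell|,|\ell'|)>L$, then $\dist(\nu h,\mathbb Z)\ge c$ by (\ref{NR}). For large $L$, (\ref{sep}) and (\ref{dl}) give $d_\ell d_{\ell'}\ge c\,\delta|\ell|^{1/2}$. Hence $\|\mathcal K_{\ell\ell'}\|\le CL^{-1/4}$.
\end{itemize}
Choose first $L$ large and then $\eta$ small. The sum over the diagonals of the suprema of $\|\mathcal K_{\ell\ell'}\|$ is then at most $1/4$. Since $\langle\ell\rangle^s\le2\langle\ell'\rangle^s+C_s\langle h\rangle^s$, Young's inequality gives
$$[\mathcal Kg]_0\le\tfrac14[g]_0,\qquad [\mathcal Kg]_s\le\tfrac12[g]_s+C_s\delta^{-3/2}\|u\|_{s+\sigma}[g]_0 .$$
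The operator $\operatorname{sgn}\mathcal D$ is an isometry in all these norms. The Neumann series for $(\operatorname{sgn}\mathcal D+\mathcal K)^{-1}$ therefore converges and is $\delta$-tame. Finally
$$\mathcal H^{-1}=|\mathcal D|^{-1/2}(\operatorname{sgn}\mathcal D+\mathcal K)^{-1}|\mathcal D|^{-1/2},$$
and $[\,|\mathcal D|^{-1/2}g]_s\le\delta^{-1/2}[g]_{s+1/4}$ by (\ref{dl}). $\blacksquare$\\

Given $f=(f_0,f_1,f_2)$, apply Lemma \ref{inv} to $f_0$. Then apply Lemma \ref{CR} to $(f_1,f_2)-\mathcal S(H,\dot\lambda)$, and let $\mathfrak R(u)f$ be the increment (\ref{udot}). Under (\ref{D1}) and (\ref{D2}), the operator $\mathfrak R(u)$ is $\delta$-tame, and Lemma \ref{deriv} gives
\begin{equation}\label{approx}
\|\PP'(u)\mathfrak R(u)f-f\|_0\le C\delta^{-\kappa}\|\PP(u)\|_\sigma\|f\|_\sigma .
\end{equation}
We now fix $\sigma$ and $\kappa\geq1$, and take $M=32\kappa$.\\

\textbullet\ {\bf The iteration.} Put $N_k=\delta^{-\kappa(3/2)^k}$, $u^{0}=u^*$ and $G_{-1}=I\times[\frac12,1]$. Suppose that $u^k$ is defined on $G_{k-1}$. Let $G_k\subset G_{k-1}$ be the closed set where $u^k$ satisfies (\ref{D1}) and (\ref{D2}) with $(1+2^{-k})\delta$ in place of $\delta$. On $G_k$ define
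$$h^k=\mathfrak R(u^k)\PP(u^k),\qquad u^{k+1}=u^k-S_{N_k}h^k .$$
We prove by induction that, for small $\eta$,
\begin{equation}\label{ind}
\|u^k-u^*\|_{2\sigma}\le\eta^4,\qquad \|\PP(u^k)\|_0\le N_k^{-16}.
\end{equation}
For $k=0$ this follows from Lemma \ref{formal}, since $N_0^{-16}=\eta^M$.

Assume (\ref{ind}) up to the index $k$. For $i\le k$ and $s\ge2\sigma$, tameness and (\ref{moser}) give
$$1+\|u^{i+1}\|_s\le C_sN_i^{2\sigma+1}(1+\|u^i\|_s).$$
Since $N_0\cdots N_{k-1}\le N_k^2$, we obtain $\|u^k\|_s\le C_sN_k^{4\sigma+3}$ for every $s$, with a new constant independent of $k$. Consequently
$$\|\PP(u^k)\|_s+\|h^k\|_s\le C_sN_k^{4\sigma+4}.$$
The exponent does not depend on $s$. Interpolating between (\ref{ind}) and a sufficiently high norm gives $\|\PP(u^k)\|_s\le C_sN_k^{-15}$ for all $s$. Hence $\|h^k\|_0\le CN_k^{-14}$, and a second interpolation gives
\begin{equation}\label{hk}
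\|h^k\|_s\le C_sN_k^{-13}\qquad\mbox{for all }s .
\end{equation}
This implies the first part of (\ref{ind}) for $k+1$. By (\ref{moser}) and (\ref{approx}),
\begin{align*}
\|\PP(u^{k+1})\|_0&\le C\big(N_k\|\PP(u^k)\|_\sigma^2+\|h^k-S_{N_k}h^k\|_\sigma+\|h^k\|_\sigma^2\big)\\
&\le CN_k^{-26}\le N_{k+1}^{-16}.
\end{align*}
The induction is complete.

On $G_\infty=\bigcap G_k$ the sequence converges in all norms to a zero $u$ of $\PP$, and $\|u-u^*\|_s\le C_s\eta^4$. Thus $w=\Phi_n\cos\tau+O(\eps)$ in $\B_2$ and $\lambda=\lambda_n+O(\eps^2)$. This proves (\ref{est}) for $y=\eps w(\omega t,x)$ with $\omega=\sqrt\lambda$. The period is least because the first harmonic does not vanish.

For the regularity, write (\ref{main}) as
$$(\theta^{p+1}J^{-\gamma})_r=\gamma\theta^p\big(p\theta'q^{-4}-rq^{-2}y_{tt}\big).$$
Integrating from $r=1$ shows that $J$ is $C^k$ in $r$ near the surface whenever $y$, $y_{tt}$, $\theta'$ and $\theta/(1-r)$ are. Then $y$ is $C^{k+1}$. The same holds for all time derivatives. This gives $C^2$ regularity, and $C^\infty$ regularity for integer $p$. Near the center the same equation and $q^3=3\int_0^1J(t,sr)s^2ds$ gain one derivative in $r^2$ at each step.\\

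\textbullet\ {\bf The size of $G_\infty$.} By (\ref{hk}), the values of $\nu$ and $\mu_j$ for $u^k$ and $u^{k-1}$ differ by at most $CN_{k-1}^{-13}$. This is much smaller than $16^{-k}\delta$. So a condition which defines $G_k$, $k\geq1$, can fail on $G_{k-1}$ only for $\ell>2^k$.

By (\ref{NR}), no condition fails for $\ell\le L_\eta$, where we can take $L_\eta=L$ in case (a) and $L_\eta\to\infty$ as $\eta\to0$ in case (b). For each $\ell$, only $O(\ell)$ values of $j$ can violate $|\nu\ell-j|\ge2\delta\ell^{-2}$ or $|\nu^2\ell^2-\mu_j|\geq 2\delta\ell^{-1/2}$, and they satisfy $j\le C\ell$. Write $\Delta$ for the difference between two points of $G_{k-1}$.

In case (a), fix $\alpha$. Then $|\Delta\nu|\ge c|\Delta p|$ by (\ref{nu}) and (\ref{ind}). We show in Appendix 2 that
\begin{equation}\label{dmu}
|\Delta\mu_j|\le Cj^{4/3}|\Delta p|+\|\Delta\bar V\|_{L^\infty}.
\end{equation}
These constants do not deteriorate when $I$ shrinks. So we may assume that $L$ was chosen so large that $|\Delta(\nu^2\ell^2-\mu_j)|\ge c\,\ell^2|\Delta p|$ for $\ell>L$. Each pair $(\ell,j)$ then removes a set of $p$ of measure at most $C\delta\ell^{-5/2}$. Summing over $j,\ell,k$, we find that the complement of $G_\infty$ in $I\times[\frac12,1]$ has measure at most
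$$C\delta\sum_k\sum_{\ell>2^k}\ell^{-3/2}\le C\eta^2 .$$
This is summable over dyadic $\eta$. By Fubini's theorem, for almost every $p\in I$ the measure of the excluded $\alpha$ tends to $0$ as $\eta\to0$.

In case (b), (\ref{nu}) and (\ref{ind}) give $|\Delta\nu|\ge c\,\eta^2|\Delta\alpha|$. Since $V\in\mathfrak A$ at $u^*$, the mean $\bar V$ has no term of order $\eps$. Hence $|\Delta\mu_j|\le C\eta^2|\Delta\alpha|$. For large $\ell$, each pair $(\ell,j)$ therefore removes a set of $\alpha$ of measure at most $C\delta\eta^{-2}\ell^{-5/2}=C\ell^{-5/2}$. The total is at most
$$C\sum_k\max(L_\eta,2^k)^{-1/2},$$
which tends to $0$ as $\eta\to0$.

In both cases let $\mathcal E$ be the set of all $\eta\alpha$ with $\eta$ small and dyadic and $(p,\alpha)\in G_\infty$. Case (b) proves Theorem \ref{T2}. By Proposition \ref{nondeg}, case (a) applies at all but countably many $p_0\in(1,5)$ with $\lambda_n(p_0)>0$. The interiors of countably many intervals $I$ cover these points. Intersecting the resulting sets of full measure over $n$ proves Theorem \ref{T1}, 1). $\blacksquare$

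\section{Non-vanishing of the twist}

Theorem \ref{T1}, 2) follows from Theorem \ref{T2}, Proposition \ref{nondeg} and the next result.

\begin{Proposition}
The function $p^2\mathcal T_n(p)$ extends meromorphically to a neighborhood of $[0,5)$, and is regular at $p=0$. If $n=2$ or $n$ is odd, it does not vanish at $p=0$.
\end{Proposition}

{\bf Proof}\ Substitute $y=p\tilde y$. This replaces $\eps$ by $p\eps$, and so multiplies the twist by $p^2$. Since $\log J=O(p)$, the Taylor coefficients in $\tilde y$ of $p^{-1}F(p\tilde y)$ and of $a$ are holomorphic in $p$ near $[0,5)$. Here we regard them as multilinear maps from $\B_1$ to $\B_0$ in the variable $r^2$.

By Propositions \ref{spec} and \ref{nondeg}, $y_{20}$, $y_{22}$ and $\lambda^{(2)}$ are meromorphic, and so is $a_2$. The series in (\ref{twist}) is $1/\pi$ times the integral over $(0,\pi)^2$ of $a_1(\xi)a_1(\xi')$ against the Neumann Green function
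$$\frac{\cos(\nu_0\min(\xi,\xi'))\cos(\nu_0(\pi-\max(\xi,\xi')))}{\nu_0\sin\pi\nu_0},\qquad \nu_0^2=\lambda_n .$$
Using $r$ as the variable of integration, we see that it is meromorphic too. At $p=0$ we have $\lambda_{2n}<4\lambda_n<\lambda_{2n+1}$ and $n<\nu_0<n+1$, so there is no pole.

Let $p=0$ from now on. Then $x=r^2$ and $\theta=(1-x)/4$. Put $d=r\tilde y_r+3\tilde y$. We have $a=e^{-d}$, and the equation becomes $\tilde y_{tt}+r^{-1}(\theta(e^{-d}-1))_r=0$. Hence
$$d_{tt}+\mathcal M(1-e^{-d})=0,\qquad \mathcal Mf=-r^{-1}(r\theta f)_{rr}.$$
The operator $\mathcal M$ is symmetric for $(f|g)=\int_0^1fg\,\theta r^2dr$, and
$$\mathcal Mx^i=(i+1)(i+\tfrac32)x^i-i(i+\tfrac12)x^{i-1}.$$
Let $\phi_j$ be its monic eigenpolynomial of degree $j-1$, with eigenvalue $\lambda_j=j(j+\frac12)$. Put $\phi=\phi_n$ and $\lambda=\lambda_n$. After rescaling $\eps$, the formal solution is
$$d=\eps\phi\cos\tau+\frac{\eps^2}4\Big(\phi^2+\frac{\mathcal M}{\mathcal M-4\lambda}\phi^2\cos2\tau\Big)+\cdots .$$
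Solvability at third order gives $\lambda^{(2)}=-\lambda\Sigma_2/4$, where
$$\Sigma_2=\frac1{(\phi|\phi)}\Big(\phi^2\Big|\frac{\mathcal M-2\lambda}{\mathcal M-4\lambda}\phi^2\Big).$$
Expanding $\omega e^{d/2}$ gives $a_1=\phi/2$ and $2\av(a_2)=\lambda^{(2)}/\lambda+\frac38\av(\phi^2)$. So the twist is a positive multiple of
$$\Sigma_1-2\Sigma_2,\qquad\mbox{where}\quad \Sigma_1=\av(\phi\psi),\quad \psi=3\phi-2\lambda(\lambda+\partial_\xi^2)^{-1}\phi .$$
For $n=1$ we get $\Sigma_1=1$ and $\Sigma_2=1/3$, which settles this case.

For $n\geq2$ we compare the $2$-adic valuations of the rational numbers $\Sigma_1$ and $2\Sigma_2$. Let $\mathrm v$ be the valuation, and let $\mathcal O$ be the ring of rationals with odd denominator. The coefficients $c_i$ of $\phi_j$ satisfy
$$c_i=-\frac{(i+1)(2i+3)}{(j-1-i)(2j+2i+3)}\,c_{i+1}.$$
So $c_i$ is $\binom{j-1}i$ times a unit of $\mathcal O$, and the $\phi_j$ form a basis of $\mathcal O[x]$. In particular $\phi^2=\sum_{j\le2n-1}e_j\phi_j$ with $e_j\in\mathcal O$. The number $(\phi^2|\phi_j)/(\phi|\phi)$ is the coefficient of $\phi_n$ in the expansion of $\phi\phi_j$, so it also lies in $\mathcal O$. Thus $\Sigma_2$ is an $\mathcal O$-linear combination of the reciprocals of the integers
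$$8\lambda-2\lambda_j\in(0,8n^2+4n),\qquad 1\le j\le2n-1 .$$

For $n=2$ these integers are $37,30,19$, so $\mathrm v(2\Sigma_2)\ge0$. On the other hand $7\phi=\frac12-\frac72\cos\xi$ and $\lambda=5$. This gives $49\Sigma_1=53/16$ and $\mathrm v(\Sigma_1)=-4$.

Let $n\ge3$ be odd. Then $2\lambda$ is an odd integer, and
$$(2\lambda+2\partial_\xi^2)x^i=(2\lambda-2i^2)x^i+i(2i-1)x^{i-1}.$$
So $2\lambda+2\partial_\xi^2$ is invertible on $\mathcal O[x]$, and $\psi\equiv\phi$ modulo $2\mathcal O[x]$. Hence $\phi\psi\in\mathcal O[x]$ has degree $2n-2$, and its leading coefficient is a unit. The valuation of $\av(x^i)=4^{-i}\binom{2i}i$ is $-i-\mathrm v(i!)$, which is strictly decreasing in $i$. The leading term therefore determines $\mathrm v(\Sigma_1)$, and
$$\mathrm v(\Sigma_1)=-(2n-2)-\mathrm v((2n-2)!)\le-3(n-1)<1-\log_2(8n^2+4n)\le \mathrm v(2\Sigma_2).$$
In all these cases $\Sigma_1\ne2\Sigma_2$. $\blacksquare$

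\section{Concluding remark}

One would like to have (P$_n$) for every $n$ and every exponent outside a countable set. For even $n\ge4$ we obtain only almost every exponent. By Theorem \ref{T2}, all that is missing is that $\mathcal T_n\not\equiv0$ for these $n$.

We have not verified the hypotheses of Theorem \ref{T2} at any prescribed exponent, such as $5/3$ or the four exponents of \cite{M15}. At such a value the finite-time results of \cite{M15,J16} remain the unconditional ones. We also do not know what happens at resonant exponents or for the amplitudes outside $\mathcal E$, nor whether the periodic solutions are stable.\\

{\bfseries\Large Appendix 1}\\

We prove Lemma \ref{equil}. On compact subsets of $[0,R)$, the function $\Theta$ is analytic in $p$ and in the square of its argument. So only the surface needs attention. Put $\zeta=1-r$ and $r\Theta(Rr)=\zeta U(\zeta)$. The Lane-Emden equation becomes
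$$U(\zeta)=\alpha-R^2\zeta^{p+1}\int_0^1(1-t)t^p(1-t\zeta)^{1-p}U(t\zeta)^pdt,$$
where $\alpha=U(0)$. Fix $p_0\in[0,5)$, with the corresponding values $R_0$ and $\alpha_0>0$, and regard $(p,R,\alpha)$ as independent complex parameters near $(p_0,R_0,\alpha_0)$. For small $\zeta_0$ the equation is solved by contraction in $C[0,\zeta_0]$, holomorphically in the parameters. Applying $\zeta\partial_\zeta$ repeatedly shows that $U=\alpha-\zeta^{p+1}U_1$, where all $(\zeta\partial_\zeta)^kU_1$ are bounded.

At $\zeta=\zeta_0$, match the value and the derivative of $\zeta U$ with those of $r\Theta(Rr)$. At the base point, the Jacobian of these two equations with respect to $(R,\alpha)$ is, up to the signs of its rows,
$$\begin{pmatrix}-\alpha_0/R_0+o(1)&o(1)\\ O(1)&1+o(1)\end{pmatrix}\qquad\mbox{as }\zeta_0\to0 .$$
Hence $R$ and $\alpha$ are holomorphic in $p$. So is the normalizing factor in (\ref{LE}). This proves 1).

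For $p\ge1$ the form of $U$ shows that $\theta/\zeta$ and $\theta'$ are of class $\B_2$ in the variable $\zeta$ near the surface, smoothly in $p>1$. Moreover
$$\pi-\xi=\sqrt\zeta\int_0^1t^{-1/2}(\theta/\zeta)(t\zeta)^{-1/2}dt .$$
So $(1-x)/\zeta$ is a positive function of the same class. Near the center, $x/r^2$ is positive and analytic in $r^2$. The chain rule shows that the change of variable from $r^2$ to $x$ preserves $\B_2$ and smooth dependence on $p$. This proves 2). $\blacksquare$\\

{\bfseries\Large Appendix 2}\\

We prove (\ref{dmu}). By the min-max principle, it suffices to show that $|\partial_p\mu_j|\le Cj^{4/3}$ for fixed $\bar V$. The Liouville transformation turns $-\Lambda+\bar V$ into
$$-\partial_\xi^2+Q+\bar V-\frac{(2p+5)^2}{16},\qquad Q=\frac1{2\sin^2(\xi/2)}+\frac{p^2-1/4}{4\cos^2(\xi/2)} .$$
By Hardy's inequality the form domain is $H_0^1(0,\pi)$ for all $p\in I$. Let $\psi$ be the normalized $j$-th eigenfunction. Then
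$$|\partial_p\mu_j|\le C\int_0^\pi\frac{\psi^2}{\cos^2(\xi/2)}d\xi .$$

Put $\mu'=\mu_j+(2p+5)^2/16$ and $E=\psi'^2+(\mu'-Q)\psi^2$. Then
$$E'=-Q'\psi^2+2\bar V\psi\psi' .$$
By the first step of the proof of Lemma \ref{reg}, the eigenfunction of $-\Lambda+\bar V$ and its $x$-derivative are bounded. Hence $E$ vanishes at both ends. Let $\xi_*$ be the minimum point of the convex function $Q$. Multiplying by $\xi-\xi_*$ and integrating gives
$$\int_0^\pi(\xi-\xi_*)Q'\psi^2d\xi=\int_0^\pi\big(E+2(\xi-\xi_*)\bar V\psi\psi'\big)d\xi\le Cj^2 .$$
Thus $\int\psi^2\cos^{-3}(\xi/2)d\xi\le Cj^2$. H\"older's inequality gives $\int\psi^2\cos^{-2}(\xi/2)d\xi\le Cj^{4/3}$. $\blacksquare$

\end{document}
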